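\documentclass[11pt]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Ks}{K^{\mathrm{sep}}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ptor}{\Phi_{\mathrm{tor}}}
\newcommand{\Dd}{\Delta^{\mathrm{div}}}
\newcommand{\ult}[1]{{}^*\!#1}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fh}{\mathfrak{h}}
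\newcommand{\hhat}{\widehat{h}}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Aut}{Aut}

\title[Mixed and differential Mordell--Lang theorems]{Mixed and differential Mordell--Lang theorems for Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Phi$ be a Drinfeld module of generic characteristic over a global function field. We prove a Mordell--Lang theorem for the product of a power of $\Phi$ with a semiabelian variety. Siegel's theorem for $\Phi$ is the case of a line in $\Ga\times\Gm$. Over the separable closure of $\Fq(t)$, we also show that the solutions of any system of algebraic differential equations in a $\Phi$-submodule of finite rank form a finite union of cosets.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

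Siegel's finiteness theorem for integral points \cite{Sie} rests, in genus $0$, on a statement about a curve in $\Gm^2$ and a finitely generated group of units. That statement later became the simplest case of the Mordell--Lang theorem. For a Drinfeld module $\Phi$ of generic characteristic over a finite extension $K$ of $\Fq(t)$, an analogue of Siegel's theorem was conjectured by Ghioca and Tucker \cite{GT08a}. They proved it when $K$ has a single infinite place \cite{GT07}, and Coccia and Ghioca \cite{CG} proved it in general: a finitely generated $\Phi$-submodule $\Gamma\subset K$ has only finitely many points which are $S$-integral with respect to a given $\alpha\in K$.

Once $S$ is large enough, the integrality of $\gamma$ means that $\gamma-\alpha$ is an $S$-unit. So this is again a Mordell--Lang statement, but of a mixed kind. It concerns the line $x-y=\alpha$ in $\Ga\times\Gm$, with a $\Phi$-module in the first factor and an ordinary group in the second. We prove the corresponding statement for all subvarieties, all semiabelian varieties and all submodules of finite rank.

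\begin{theorem}\label{mixed}
Let $q$ be a power of a prime $p$, and let $\Phi$ be a Drinfeld module of generic characteristic over a finite extension $K$ of $\Fq(t)$. Let $\Gamma\subset\Ga^g(\Kbar)$ be a $\Phi$-submodule of finite rank. Let $G$ be a semiabelian variety over $\Kbar$, and let $\Lambda\subset G(\Kbar)$ be a subgroup for which $\Lambda\otimes\mathbb{Z}_{(p)}$ is a finitely generated $\mathbb{Z}_{(p)}$-module.

If $X\subset\Ga^g\times G$ is an irreducible closed subvariety in which $X\cap(\Gamma\times\Lambda)$ is Zariski dense, then
$$X=(\gamma+B)\times Y,$$
where $\gamma\in\Gamma$, $B\subset\Ga^g$ is a connected algebraic $\Phi$-submodule, and $Y\subset G$ is a subvariety in which $Y\cap\Lambda$ is Zariski dense.
\end{theorem}

The hypothesis on $\Lambda$ is the one in Hrushovski's theorem \cite{Hru}, which describes the possible factors $Y$.

The two factors cannot interact because they behave in opposite ways under differentiation. The points of $\Lambda$ satisfy many differential equations, a fact which underlies the work of Abramovich--Voloch \cite{AV}, Buium \cite{Bui} and Hrushovski \cite{Hru}. Our second theorem says that the points of $\Gamma$ satisfy only the obvious ones. If $K$ is separable over $\Fq(t)$, the Hasse derivatives $\dd_0,\dd_1,\dots$ with respect to $t$ act on $\Ks$. A \emph{differential polynomial} is a polynomial in the symbols $\dd_jX_l$, with $j\ge0$ and $1\le l\le g$.

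\begin{theorem}\label{diff}
Assume that $K$ is separable over $\Fq(t)$, and let $\Gamma\subset\Ga^g(\Ks)$ be a $\Phi$-submodule of finite rank. Then the common zeros in $\Gamma$ of any set of differential polynomials over $\Ks$ form a finite union of sets $(\gamma+B)\cap\Gamma$, where $\gamma\in\Gamma$ and $B$ is an algebraic $\Phi$-submodule of $\Ga^g$. The polynomials vanish on all $\Ks$-points of each $\gamma+B$.
\end{theorem}

For finitely generated modules, the equation may vary with the point. Let $h$ be the Weil height, and let $h(P)$ be the largest height of a coefficient of $P$. A \emph{$\Phi$-linear form} is a map $\varphi(x)=\sum_l\varphi_l(x_l)$ whose coefficients $\varphi_l$ are endomorphisms of $\Phi$.

\begin{theorem}\label{moving}
Assume that $K$ is separable over $\Fq(t)$. Let $\Gamma\subset\Ga^g(K)$ be a finitely generated $\Phi$-submodule, and let $D\ge1$. There are a constant $C$ and finitely many nonzero $\Phi$-linear forms with the following property. If $\gamma\in\Gamma$ is a zero of a nonzero differential polynomial $P$ over $K$ of order and degree at most $D$, then one of these forms $\varphi$ satisfies
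$$h(\varphi(\gamma))\le C\,(h(P)+1).$$
\end{theorem}

Already for $g=1$ these results go well beyond Siegel's theorem.

\begin{corollary}\label{units}
Let $\Gamma\subset\Kbar$ be a $\Phi$-submodule of finite rank, and let $r\ge1$.
\begin{enumerate}
\item[(i)] If $G$ and $\Lambda$ are as in Theorem~\ref{mixed} and $f$ is a rational function on $G$, then $\Gamma\cap f(\Lambda)$ is finite. In particular, for a finite set $S$ of places of $K$, only finitely many points of $\Gamma$ are sums of $r$ $S$-units.
\item[(ii)] Suppose that $K$ is separable over $\Fq(t)$ and that $\Gamma\subset K$ is finitely generated. Then these points satisfy $h(\gamma)\le C(\deg S+1)$, with $C$ independent of $S$.
\end{enumerate}
\end{corollary}

The theorem of \cite{CG} is part (i) for $G=\Gm$ and $f(y)=\alpha+y$. The linear dependence on $S$ in (ii) is optimal, since every nonzero $\gamma\in K$ is an $S$-unit for some $S$ of degree $O(h(\gamma))$. Generic characteristic is needed: for $\Phi_t(x)=x^q$ over $\Fq(\theta)$, the points $(\theta^{q^n},\theta^{q^n})$ show that the conclusion of Theorem~\ref{mixed} fails for the diagonal of $\Ga\times\Gm$. Our constants are not effective, and we do not treat fields of higher transcendence degree.

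We take a sequence of points of $\Gamma$, view it as one point $x$ over an ultrapower of $\Kbar$, and compute the transcendence degree of the first $m$ derivatives of $x$ up to an error independent of $m$. As in \cite{GT07,CG}, the starting point is a place where the sequence has large poles. The coordinates with poles there are handled through their polar parts. An algebraic relation among the derivatives forces an additive one, and Zywina's $\infty$-adic open image theorem \cite{Zyw} turns that into a $\Phi$-linear relation. For the other coordinates we follow Siegel's idea of dividing by a large element, here $t^i$. With many derivatives available, Liouville's inequality then suffices, and no linear forms in logarithms are needed. Division points are handled by equidistribution.

When $G$ is trivial, Theorem~\ref{mixed} is the Mordell--Lang conjecture of Denis \cite{Den92a} over the algebraic closure of $\Fq(t)$. Scanlon \cite{Sca} proved the case of torsion points, which we use; see \cite{BNS} for a recent approach by point counting. Ghioca \cite{Ghi05,Ghi10} treated varieties containing no positive-dimensional coset, for Drinfeld modules which cannot be defined over a global field. Over global fields, Ghioca and Tucker \cite{GT08b} treated cyclic modules. These papers involve neither a semiabelian factor nor differential equations, which are our subject. The action of $\Phi$ on derivatives is related to Maurischat's prolongations of $t$-motives \cite{Mau}, and our use of differences of Galois conjugates follows \cite{Ghi10}.

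Section~\ref{notation} fixes notation and states the three theorems which we quote. Section~\ref{proof} establishes the key Proposition~\ref{key} and then deduces the results above.

\section{Notation}\label{notation}

\subsection{Drinfeld modules}
Put $A=\Fq[t]$, $F(x)=x^p$ and $\tau(x)=x^q$. Let $M=\Kbar\{F\}$ be the ring of additive polynomials. Its left ideals are principal, so left $M$-modules have a well-defined rank. The Drinfeld module is the $\Fq$-algebra map $\Phi:A\to K\{\tau\}$ with
$$\Phi_t=t+a_1\tau+\dots+a_d\tau^d,\qquad d\ge1,\quad a_d\ne0.$$
It acts diagonally on $\Ga^g$, and $\Ptor\subset\Ks$ denotes its torsion module. The endomorphism ring $\cR$ of $\Phi$ over $\Kbar$ is a commutative domain, finite over $A$, and contained in $\Ks\{\tau\}$ \cite[Section~4.7]{Gos}. After a finite separable extension, we assume that $\cR\subset K\{\tau\}$.

Throughout, $\Delta\subset K$ is a finitely generated $\cR$-module, and
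$$\Dd=\{x\in\Kbar:\Phi_a(x)\in\Delta\text{ for some nonzero }a\in A\}\subset\Ks.$$
Any submodule $\Gamma$ of finite rank lies in some $(\Dd)^g$ after a finite extension of $K$. This extension can be taken separable if $\Gamma\subset(\Ks)^g$.

An \emph{isogeny} is a $g\times g$ matrix $\psi$ over $\cR$ with nonzero determinant. There is then a matrix $\psi'$ over $\cR$ with $\psi\psi'=\psi'\psi=\Phi_a$ for some $a\ne0$.

\subsection{Valuations and heights}
We normalize the absolute values $|\cdot|_v$ of $K$ to satisfy the product formula, and fix an extension of each to $\Kbar$. Put $\|x\|_v=\log\max(|x|_v,1)$. The Weil height on $\Kbar$ is normalized by $h(x)=\sum_v\|x\|_v$ for $x\in K$. The canonical height $\hhat$ of \cite{Den92b} differs from $h$ by a bounded function, satisfies the triangle inequality, and obeys $\hhat\circ\Phi_a=q^{d\deg a}\,\hhat$. The poles of the elements of $\Delta$ lie in a fixed finite set of places.

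\subsection{Hasse derivatives}
Let $p^e$ be the inseparable degree of $K/\Fq(t)$. Fix a separating element $\eta\in K$, with $\eta=t$ if $e=0$. The map $x\mapsto\sum_j\dd_j(x)\varepsilon^j$ is the unique ring homomorphism $\Ks\to\Ks[[\varepsilon]]$ which is the identity modulo $\varepsilon$ and sends $\eta$ to $\eta+\varepsilon$. We have $\dd_i\dd_j=\binom{i+j}{j}\dd_{i+j}$. The $\dd_j$ commute with the Galois action and extend continuously to the completions of $K$.

On $K$ we have $\ord_v\dd_jx\ge\ord_vx-c_vj$ for a constant $c_v$. For all but finitely many $v$ we can take $c_v=1$, and the $\dd_j$ preserve the local ring. Hence
\begin{equation}\label{hder}
h(\dd_jx)\le(j+1)h(x)+O_j(1)\qquad(x\in K).
\end{equation}
For an additive polynomial $R=\sum_sc_sF^s$ over $\Ks$,
\begin{equation}\label{chain}
\dd_j(R(x))=\sum_s\ \sum_{0\le ip^s\le j}\dd_{j-ip^s}(c_s)\,(\dd_ix)^{p^s}.
\end{equation}

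For a tuple $x$, let $J_mx$ be the tuple of all $\dd_jx_l$ with $0\le j\le m$. When $R=\Phi_a$, the only term on the right of \eqref{chain} which involves $\dd_jx$ is $a\,\dd_jx$. It follows that $K(J_mx)$ is an algebraic extension of $K(J_m\psi(x))$ for every isogeny $\psi$.

\subsection{Twisted Laurent series}
For an algebraically closed field $\kappa$ of characteristic $p$, let $\cD_\kappa=\kappa((F^{-1}))$ be the skew field in which $Fc=c^pF$. It is complete for the absolute value with $|F|=p$ which is trivial on $\kappa$. Thus $|\Phi_t|=q^d$. We write $\cD$ for $\cD_{\Kbar}$ and $\cC$ for $\cD_{\Fbar}$. Solving for the coefficients one at a time gives a series $u=\sum_{i\ge0}u_i\tau^{-i}$ over $\Ks$ with
$$u_0\ne0\qquad\text{and}\qquad\Phi_tu=u\tau^d.$$
This construction goes back to Drinfeld and to Yu \cite{Yu}.

\subsection{Ultrapowers}\label{ultra}
Fix a nonprincipal ultrafilter on $\mathbb{N}$, and write $\ult{Z}$ for the ultrapower of a set $Z$. An element $x\in\ult{Z}$ is represented by a sequence $(x(n))_n$. Limits in $n$, and the words ``almost all $n$'', refer to the ultrafilter. We identify $Z$ with the constant sequences. A \emph{Hasse field} is a subfield of $\ult{\Ks}$ which contains $K$ and is stable under every $\dd_j$.

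Let $N\subset\ult{\Kbar}$ be an $\cR$-submodule. A tuple $x$ is \emph{independent modulo $N$} if $\varphi(x)\notin N$ for every nonzero $\Phi$-linear form $\varphi$. Every tuple can be \emph{split along $N$}: there is an isogeny $\psi$ with $\psi(x)=(y,z)$, where $y$ is independent modulo $N$ and $z$ has coordinates in $N$. Indeed, take for the last rows of $\psi$ a maximal $\cR$-independent family of forms with $\varphi(x)\in N$.

\subsection{Three known theorems}
The first two are due to Scanlon and to Faber; the second was also proved by Gubler \cite{Gub}.

\begin{theorem}[{\cite[Theorem~1]{Sca}}]\label{scanlon}
The Zariski closure of a subset of $\Ptor^g$ is a finite union of translates of algebraic $\Phi$-submodules.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{Fab}}]\label{faber}
Suppose that a sequence in $\Ptor^g$ has only finitely many terms in each proper closed subvariety. Then, at every place $v$, its Galois orbits over $K$ equidistribute for the canonical measure of $\Phi_t$ acting on $(\mathbb{P}^1)^g$.
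\end{theorem}

The third is a special case of Zywina's theorem.

\begin{theorem}[{\cite[Theorem~1.2]{Zyw}}]\label{zywina}
Let $K'/K$ be finite. There are integers $r\ge1$ and $f$, and an element $\sigma\in\Aut(\Kbar/K')$ acting on $\Fbar$ as $\tau^f$, such that $\sigma(u)\tau^f=\Phi_{t^r}u$.
\end{theorem}

Indeed, Zywina shows that the image of the representation $\sigma\mapsto\sigma(u)\tau^{\deg\sigma}u^{-1}$ of the Weil group of $K'$ contains a subgroup of finite index in the centralizer of $\cR$ in $\Kbar((\tau^{-1}))^\times$. This centralizer contains $\Phi_t$.

\section{Proofs of our main results}\label{proof}

\subsection{Algebraic preliminaries}

\begin{lemma}\label{forms}
Let $a\in A$ be nonconstant. A nonzero left submodule $N\subset M^g$ with $N\Phi_a\subset N$ contains $F^s\varphi$ for some $s\ge0$ and some nonzero $\Phi$-linear form $\varphi$. In particular, every proper algebraic $\Phi$-submodule of $\Ga^g$ is killed by a nonzero $\Phi$-linear form.
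\end{lemma}

\begin{proof}
Choose a minimal set of coordinates supporting a nonzero element of $N$, and suppose that it contains the first coordinate. The elements of $N$ supported on this set embed in $M$ by the first projection. So they are the left multiples of a single $R=(R_l)$, and $R\Phi_a=\Psi R$ for some $\Psi\in M$.

Write each nonzero $R_l$ as $F^{s_l}R_l'$ with $R_l'$ separable, and put $R_l'=0$ otherwise. The linear coefficient of $\Psi$ is $a^{p^{s_l}}$, so the $s_l$ have a common value $s$. Thus $R_l'\Phi_a=\Psi'R_l'$, where $\Psi'=F^{-s}\Psi F^s$. The kernel of $R_1'$ is finite and stable under $\Phi_a$. Hence $SR_1'=\Phi_c$ for some $S\in M$ and some nonzero $c\in\mathbb{F}_p[a]$. Then $S\Psi'=\Phi_aS$, and each $\varphi_l=SR_l'$ commutes with $\Phi_a$.

A comparison of lowest terms shows that a nonzero element of $M$ commuting with $\Phi_a$ is separable. The commutator of $\varphi_l$ with any $\Phi_b$ commutes with $\Phi_a$ and has no linear term, so it vanishes. Therefore $\varphi_l\in\cR$, and $F^s\varphi=(F^sSF^{-s})R\in N$. For the last assertion, let $N$ consist of the additive polynomials vanishing on the submodule.
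\end{proof}

Next, a single differential equation has many independent consequences.

\begin{lemma}\label{prolong}
Let $k$ be a Hasse field and let $x\in(\ult{\Ks})^g$.
\begin{enumerate}
\item[(i)] If a nonzero differential polynomial over $k$ vanishes at $x$, then $g(m+1)-\trdeg_kk(J_mx)$ is unbounded as $m\to\infty$.
\item[(ii)] If $x_1,\dots,x_g$ are algebraically dependent over $k$, then there is an index $l$ such that, for all $m$, $J_mx_l$ is algebraic over $k(J_mx_i:i\ne l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be a power of $p$ such that the entries of $J_{Q-1}x$ are algebraically dependent over $k$. Write a relation of least degree as $P\big(((\dd_jx_l)^{p^s})_{j,l}\big)=0$, with $s$ maximal. Some partial derivative of $P$ is a nonzero polynomial. By minimality of the degree, the values $c_{j,l}$ of the partial derivatives at our point are not all zero.

For $r\ge1$, apply $\dd_{rQp^s}$ to the relation. For $j<Q$, Lucas' theorem gives $\dd_{rQ}\dd_j=\dd_{rQ+j}$, and also $\dd_i\dd_j=0$ whenever $i<rQ\le i+j$. We obtain
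$$\sum_{j<Q}\sum_lc_{j,l}\,(\dd_{rQ+j}x_l)^{p^s}\in k[J_{rQ-1}x].$$
Thus each block of $Q$ consecutive orders carries a new relation, which proves (i). For (ii), take $Q=1$ and an index $l$ with $c_{0,l}\ne0$, and use induction on $m$.
\end{proof}

Let $\cL=\bigoplus_{j\ge0}M\dd_j$ be the module of additive differential polynomials in one variable. We identify $M$ with $M\dd_0$, and write $L_{(0)}$ for the component of $L$ in $M$. Formula \eqref{chain} defines $L\circ\Phi_a\in\cL$. We make $\cL$ a module over the commutative ring $\Kbar[T]$ by $TL=L\circ\Phi_t$.

Give $F^s\dd_j$ the weight $jp^s$, and let $\wt(L)$ be the largest weight of a term of $L$. By \eqref{chain},
$$\wt(TL)\le\wt(L)\qquad\text{and}\qquad|(TL)_{(0)}-L_{(0)}\Phi_t|\le q^d\wt(L).$$
Consequently the limit
$$L^\flat=\lim_{i\to\infty}(T^iL)_{(0)}\,\Phi_t^{-i}$$
exists in $\cD$. The map $L\mapsto L^\flat$ is left $M$-linear, commutes with $\Aut(\Kbar/K)$, and satisfies
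\begin{equation}\label{flat}
(TL)^\flat=L^\flat\Phi_t,\qquad|L^\flat-L_{(0)}|\le\wt(L).
\end{equation}
The same definitions apply over any algebraically closed field containing $\Kbar$. Let $\cL_0\subset\cL$ be the kernel of $\flat$.

\begin{lemma}\label{kernel}
\begin{enumerate}
\item[(i)] $\cL/M$ is a torsion $\Kbar[T]$-module.
\item[(ii)] $\cL_0$ is the $\Kbar[T]$-torsion submodule of $\cL$. It is also the set of all $L\in\cL$ which vanish on $\Ptor$.
\item[(iii)] No nonzero element of $\cL_0$ involves only the $\dd_j$ with $p^e\mid j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{chain}, $(F^s\dd_j)\circ\Phi_a$ equals $a^{p^s}F^s\dd_j$ plus terms of lower order, for $j\ge1$. So a suitable product of factors $T-t^{p^s}$ lowers the order of any $L\notin M$, which proves (i). We also see that $a(T)$ is injective on $\cL$ for each nonzero $a\in A$.

Both $\cL_0$ and the set of $L$ vanishing on $\Ptor$ are $\Kbar[T]$-submodules which meet $M$ in $0$. By (i), they are torsion modules. Conversely, let $L$ be a torsion element, with minimal polynomial $f=\sum c_iT^i$. Then $\sum c_iL^\flat\Phi_t^i=0$. If $L^\flat\ne0$, the top term would be strictly larger than the others; so $L^\flat=0$. Since $a(T)$ is injective, it is coprime to $f$. Hence $L\in a(T)\cL$, and $L$ vanishes on $\ker\Phi_a$ for every $a\ne0$. This proves (ii).

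Let $L\ne0$ involve only the $\dd_j$ with $p^e\mid j$. Choose a prime $P\in A$ of large degree and a place of $\Kbar$ above it. We may assume that $\Phi$ has good reduction there and that the nonzero coefficients of $L$ are units. We may also assume that $\pi=\eta-\bar\eta$ is a uniformizer of $K\Fbar$, where $\bar\eta$ is the residue of $\eta$, and that $\ord P=p^e$.

The element $t^{q^i}-t$ is a unit for $0<i<\deg P$. So the identity $\Phi_P\Phi_t=\Phi_t\Phi_P$ shows, by induction, that the coefficient of $\tau^i$ in $\Phi_P$ has order at least $p^e$ for these $i$. The first segment of the Newton polygon of $\Phi_P$ therefore joins $(1,p^e)$ to $(Q,p^e-b)$, where $Q\ge q^{\deg P}$ is a power of $q$ and $1\le b\le p^e$.

Let $\varpi^{Q-1}=\pi$. The polynomial $\Phi_P(\varpi^bX)/(P\varpi^b)$ is integral, and its reduction is separable of degree $Q$. Hensel's lemma gives a torsion point $\xi\in\varpi^b\,\Fbar[[\varpi]]^\times$. Now
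$$\dd_j(\varpi^i)=\binom{i/(Q-1)}{j}\varpi^i\pi^{-j}.$$
If $p^e\mid j$ and $j<Q$, Lucas' theorem gives $\binom{b/(Q-1)}{j}\equiv\binom{-b}{j}\equiv\pm1$ modulo $p$. So $(\dd_j\xi)^{p^s}$ has order $p^s\big(b/(Q-1)-j\big)$. For large $Q$, these orders are distinct for the pairs $(s,j)$ occurring in $L$. Hence $L(\xi)\ne0$, and (iii) follows from (ii).
\end{proof}

Define a set $I$ of nonnegative integers recursively: $j\in I$ if no nonzero element of $\cL_0$ involves only $\dd_j$ and the $\dd_i$ with $i\in I$, $i<j$. Then $0\in I$, and no nonzero element of $\cL_0$ is supported on $I$. Put
$$I_m=I\cap[0,m],\qquad\delta_m=\#I_m.$$
The number $\delta_m$ is the $M$-rank of the image of $\bigoplus_{j\le m}M\dd_j$ in $\cL/\cL_0$. By Lemma~\ref{kernel}(iii), $\delta_m\to\infty$, and $\delta_m=m+1$ when $e=0$.

\begin{definition}
A tuple $x\in(\ult{\Ks})^g$ is \emph{free} over a Hasse field $k$ if
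\begin{enumerate}
\item[(a)] $L(x_l)$ is algebraic over $k$ for every $L\in\cL_0$ and every $l$;
\item[(b)] $\trdeg_kk(J_mx)\ge g\delta_m-C$ for all $m$, with $C$ independent of $m$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{free}
Let $x$ be free over $k$. Then $x_1,\dots,x_g$ are algebraically independent over every Hasse field $k'\supset k$ of finite transcendence degree over $k$. If $e=0$, then all the $\dd_jx_l$ are algebraically independent over $k$.
\end{lemma}

\begin{proof}
By (a) and the definition of $I$, we have $\trdeg_kk(J_mx_l)\le\delta_m$ for each $l$. By Lemma~\ref{prolong}(ii), a dependence over $k'$ would give
$$\trdeg_kk(J_mx)\le(g-1)\delta_m+\trdeg_kk',$$
which contradicts (b). The second assertion follows from (b) and Lemma~\ref{prolong}(i).
\end{proof}

\subsection{Polar parts}
In this subsection and the next we fix a \emph{scale}, that is, a sequence of positive numbers $H_n\to\infty$. For $z\in\ult{\Kbar}$ put $\fh(z)=\lim_nh(z(n))/H_n$. Let
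$$\cF=\{z\in\ult{K}:\fh(z)<\infty\},\qquad k=\{z\in\ult{K}:\fh(z)=0\},$$
and let $\Delta_H=\ult{\Delta}\cap\cF$. By \eqref{hder}, $k$ and $\cF$ are Hasse fields. Since $\Delta/\Phi_{t^i}(\Delta)$ is finite, each $x\in\Delta_H$ can be written, for every $i\ge0$, as
\begin{equation}\label{divide}
x=\Phi_{t^i}(x^{(i)})+r_i,\qquad x^{(i)}\in\Delta_H,\quad r_i\in\Delta.
\end{equation}
We then have $\fh(x^{(i)})=q^{-di}\fh(x)$.

Let $\Omega$ be the algebraic closure of $\cF$ in $\ult{\Kbar}$. A place $v$ of $K$ defines a real valuation
$$w(z)=-\lim_n\frac{\log|z(n)|_v}{H_n}$$
on $\Omega$. It is trivial on $k$ and on $\Kbar$. For $z\in\cF^\times$ we have $w(z)\le\fh(z)$ and $w(\dd_jz)\ge w(z)$.

Let $\cO$ be the valuation ring of $w$. Let $\cP$ be the completion of $\Omega/\cO$ for the ultrametric norm $\|z\|=\max(0,-w(z))$. Note that $\|Fz\|=p\|z\|$. So, if $\kappa\subset\Omega$ is an algebraically closed subfield on which $w$ is trivial, then $\cP$ is a left $\cD_\kappa$-vector space, with $\|cz\|=|c|\,\|z\|$. Nonzero vectors whose norms lie in distinct cosets of $p^{\mathbb{Z}}$ are linearly independent. Below, $\kappa$ always denotes such a field containing $\Kbar$.

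\begin{lemma}\label{polar}
If $x\in\Delta_H$ and $L$ is an additive differential polynomial over $\kappa$, then $L(x)=L^\flat x$ in $\cP$.
\end{lemma}

\begin{proof}
By \eqref{divide}, we have $x^{(i)}=\Phi_t^{-i}x$ and $L(x)=(T^iL)(x^{(i)})$ in $\cP$. The terms of positive order have norm at most $\wt(L)\|x^{(i)}\|=\wt(L)q^{-di}\|x\|$. The remaining term is $(T^iL)_{(0)}\Phi_t^{-i}x$. Now let $i\to\infty$.
\end{proof}

The next lemma says that, after conjugation by $u$, the linear relations among polar parts have constant coefficients.

\begin{lemma}\label{basis}
Let $x\in\Delta_H^g$. There are $b_1,\dots,b_s\in\cP$, with nonzero norms in distinct cosets of $p^{\mathbb{Z}}$, and elements $C_{li}\in\cC$, such that $x_l=u\sum_iC_{li}b_i$ in $\cP$ for every $l$.
\end{lemma}

\begin{proof}
We first linearize $\Phi$ at $v$. Let $\cP_v$ be the completion of $\Kbar/\{z:|z|_v\le1\}$ for $\|\cdot\|_v$. It is a normed $\cC$-vector space. A Laurent polynomial $c\in\cD$ acts on $\Kbar$, and $\|cz\|_v\le|c|\,\|z\|_v+O_c(1)$. There is also a constant $c_0$ such that $q^{-di}\|\Phi_{t^i}(\gamma)\|_v\le\|\gamma\|_v+c_0$ for all $i$ and all $\gamma\in K$.

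For a Laurent polynomial $\nu$ with $|\nu-u^{-1}|\le\epsilon$, put $\beta_{\nu,i}(\gamma)=\tau^{-di}\nu\,\Phi_{t^i}(\gamma)$. Since $|\nu\Phi_t-\tau^d\nu|\le\epsilon q^d$, we get
$$\|\beta_{\nu,i+1}(\gamma)-\beta_{\nu,i}(\gamma)\|_v\le\epsilon(\|\gamma\|_v+c_0)+O_\nu(q^{-di}).$$
If $\nu'$ is another such polynomial, then $\beta_{\nu,i}(\gamma)-\beta_{\nu',i}(\gamma)$ obeys the same bound, with error $O_{\nu,\nu'}(q^{-di})$. By the ultrametric inequality, $\beta_{\nu,i}(\gamma)$ converges in $\cP_v$ as $\nu\to u^{-1}$, provided that $i\to\infty$ fast enough. The limit $\beta(\gamma)$ is additive in $\gamma$ and satisfies $\beta(\Phi_t(\gamma))=\tau^d\beta(\gamma)$. Moreover,
\begin{equation}\label{beta}
\|\beta(\gamma)-\nu\gamma\|_v\le\epsilon\|\gamma\|_v+O_\nu(1).
\end{equation}

As $\Delta$ is finitely generated over $\mathbb{F}_p[t]$, the $\cC$-span $V$ of $\beta(\Delta)$ has finite dimension. Its nonzero norms thus lie in finitely many cosets of $p^{\mathbb{Z}}$. So there is $\vartheta<1$ such that the smaller of two distinct norms in $V$ is at most $\vartheta$ times the larger.

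Let $W\subset\cP$ be the $\cC$-span of the $u^{-1}x_l$. We claim that if $z,z'\in W$ have the same nonzero norm, then $\|z-cz'\|<\|z\|$ for some $c\in\Fbar$. By density, we may assume that $z=\sum e_lu^{-1}x_l$ and $z'=\sum e_l'u^{-1}x_l$, with Laurent polynomials $e_l,e_l'\in\cC$. Put $z_n=\sum e_l\beta(x_l(n))\in V$, and define $z_n'$ likewise. Letting $\epsilon\to0$ in \eqref{beta} gives $\|z\|=\lim_n\|z_n\|_v/H_n$, and the same holds for every combination of this kind. By the choice of $\vartheta$, we have $\|z_n\|_v=\|z_n'\|_v$ for almost all $n$.

Now fix $\nu$ close enough to $u^{-1}$. For almost all $n$, the vectors $z_n$ and $z_n'$ agree, up to terms of smaller norm, with $\sum e_l\nu x_l(n)$ and $\sum e_l'\nu x_l(n)$. The latter elements lie in a fixed finite extension of $K$. Their quotient is a unit at $v$ whose residue lies in a fixed finite field, and so this residue has a single value $c$ for almost all $n$. Then $\|z_n-cz_n'\|_v$ is smaller than $\|z_n\|_v$, hence at most $\vartheta\|z_n\|_v$. Passing to the limit proves the claim.

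Choose $b_1,\dots,b_s\in W$ whose norms represent the cosets of $p^{\mathbb{Z}}$ occurring in $W$. By the claim, the norm of any nonzero $z\in W$ can be lowered by subtracting some $cF^jb_i$. The nonzero norms in $W$ can accumulate only at $0$ and $\infty$. Repeating the step therefore writes $z$ as a $\cC$-linear combination of the $b_i$.
\end{proof}

\begin{lemma}\label{linear}
Let $y\in\Delta_H^g$ be independent modulo $\cO$. Then the elements $\dd_jy_l$, for $j\in I$ and $1\le l\le g$, are linearly independent over $\kappa\{F\}$ in $\cP$.
\end{lemma}

\begin{proof}
Suppose that $\sum_lL_l(y_l)=0$ in $\cP$, where the $L_l$ are supported on $I$ and not all zero. Apply Lemma~\ref{basis} to $y$. By Lemma~\ref{polar} and the independence of the $b_i$, the relation is equivalent to
\begin{equation}\label{relation}
\sum_lL_l^\flat\,u\,C_{li}=0\qquad\text{for all }i.
\end{equation}
This is a system of linear equations over $\Kbar$ in the finitely many coefficients of $L=(L_l)$. So we may take $L$ to be defined over a finite extension $K'$ of $K$.

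Let $\sigma$, $r$ and $f$ be as in Theorem~\ref{zywina}. Then $\sigma$ fixes each $L_l^\flat$, and $\sigma(C_{li})=\tau^fC_{li}\tau^{-f}$. Applying $\sigma$ to \eqref{relation} gives $\sum_lL_l^\flat\Phi_{t^r}uC_{li}=0$. So $T^rL$ satisfies \eqref{relation} too. By iteration, so does every element of $\Kbar[T^r]L$.

Every nonzero ideal of $\Kbar[T]$ contains a nonzero element of $\Kbar[T^r]$. By Lemma~\ref{kernel}(i), there is thus a nonzero $P\in\Kbar[T^r]$ with $PL\in M^g$. Some $L_l$ lies outside $\cL_0$, so $PL\ne0$ by Lemma~\ref{kernel}(ii). Hence the left module
$$\{R\in M^g:R(\Phi_{t^{rj}}(y))\in\cO\text{ for all }j\ge0\}$$
is nonzero. It is stable under right composition with $\Phi_{t^r}$. Lemma~\ref{forms} gives a nonzero $\Phi$-linear form $\varphi$ with $\varphi(y)\in\cO$, a contradiction.
\end{proof}

To pass from additive relations to arbitrary ones, we adapt Kaplansky's argument on pseudo-convergent sequences \cite{Kap} to several variables.

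\begin{lemma}\label{kaplansky}
Let $\kappa\subset E\subset\Omega$ be fields such that $\kappa$ maps onto the residue field of $E$. Let $z_1,\dots,z_N\in\Omega$ satisfy $\inf_{a\in E}\|z_i-a\|=0$. If the $z_i$ are algebraically dependent over $E$, then $R(z)\in E+\cO$ for some nonzero additive polynomial $R\in\kappa[X_1,\dots,X_N]$.
\end{lemma}

\begin{proof}
For $P\in E[X_1,\dots,X_N]$, write $P(X+Y)=\sum_\alpha P^{[\alpha]}(X)Y^\alpha$. Call a nonzero $P$ \emph{stable} if $w(P^{[\alpha]}(z))>w(P(z))$ for all $\alpha\ne0$. In that case $P(z)\ne0$. Furthermore, $P(a)/P(z)$ is a unit with residue $1$ whenever $a\in E^N$ and all the $\|z_i-a_i\|$ are small enough.

By hypothesis some nonzero $P$ is not stable, and we take one of least degree. The nonzero $P^{[\alpha]}$ with $\alpha\ne0$ are stable. After scaling $P$ by an element of $E$, we may therefore assume that $\min_{\alpha\ne0}w(P^{[\alpha]}(z))=0$. For the same reason, the residue $c_\alpha$ of $P^{[\alpha]}(z)$ lies in $\kappa$. Since $P$ is not stable, $P(z)\in\cO$.

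For nonzero $\alpha$ and $\alpha'$, the element
$$\binom{\alpha+\alpha'}{\alpha}P^{[\alpha+\alpha']}(z)=(P^{[\alpha]})^{[\alpha']}(z)$$
has positive valuation. So $\binom{\alpha+\alpha'}{\alpha}c_{\alpha+\alpha'}=0$, which means that the nonzero polynomial $R=\sum_{\alpha\ne0}c_\alpha X^\alpha$ is additive. If the $\|z_i-a_i\|$ are small enough, Taylor's formula gives $P(a)\equiv R(a-z)$ modulo $\cO$. Thus $R(z)\in R(a)-P(a)+\cO$.
\end{proof}

\begin{proposition}\label{local}
Let $g\ge1$, and let $y\in\Delta_H^g$ be independent modulo $\cO$. Let $k_0\subset\Omega$ be a field containing $K$ on which $w$ is trivial. Then, for every $m$,
$$\trdeg_{k_0}k_0(J_my)\ge g\delta_m-g-g^2.$$
\end{proposition}

\begin{proof}
Let $E$ be the algebraic closure of $k_0(y)$ in $\Omega$. Let $\kappa$ be a maximal trivially valued subfield of $E$ containing $k_0$. Then $\kappa$ is algebraically closed and maps onto the residue field of $E$, and $\trdeg_\kappa E\le g$.

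Let $z$ be the tuple of the $g(\delta_m-1)$ elements $\dd_jy_l$ with $j\in I_m\setminus\{0\}$. By Lemma~\ref{polar}, their images in $\cP$ lie in the $\cD_\kappa$-span $W$ of the $y_l$. In particular, they are limits of elements of $E$. Let $N$ be the left $\kappa\{F\}$-module of additive polynomials $R$ over $\kappa$ with $R(z)\in E+\cO$. We claim that $N$ has rank at most $g^2$.

Let $R_1,\dots,R_\rho\in N$ be independent, and choose $a_i\in E$ congruent to $R_i(z)$ modulo $\cO$. By Lemma~\ref{linear}, the $a_i$ are independent over $\kappa\{F\}$ in $\cP$. So the $\kappa$-span of the $a_i^{p^j}$ with $0\le j<r$ has dimension $\rho r$ and embeds in $W$. Because $E$ has residue field $\kappa$, the elements of this span take $\rho r$ distinct positive norms.

These norms lie in at most $g$ cosets of $p^{\mathbb{Z}}$, since $\dim W\le g$. We can thus choose $s=\lceil\rho r/g\rceil$ elements $f_1,\dots,f_s$ of the span with distinct norms in a single coset. By uniqueness of expansions in base $p$, the $p^s$ products $\prod f_i^{n_i}$ with $0\le n_i<p$ have distinct valuations. They are therefore linearly independent over $\kappa$. They are also polynomials of degree at most $sp^r$ in $a_1,\dots,a_\rho$, and $\kappa[a_1,\dots,a_\rho]$ has dimension at most $g$. Hence $p^s\le C(sp^r)^g$, with $C$ independent of $r$. Letting $r\to\infty$ gives $\rho\le g^2$, as claimed.

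After at most $g^2$ entries of $z$ are discarded, the remaining ones therefore support no nonzero element of $N$. By Lemma~\ref{kaplansky}, they are algebraically independent over $E$.
\end{proof}

\subsection{Finitely generated modules}
For coordinates without a pole, reduction at $w$ loses only a bounded amount of transcendence degree.

\begin{lemma}\label{liouville}
Let $z\in(\Delta_H\cap\cO)^g$. Let $N=\trdeg_kk(J_mz)$, and let $\bar N$ be the transcendence degree over $k$ of the residues of the entries of $J_mz$. Then $\bar N\ge N-2g$.
\end{lemma}

\begin{proof}
Suppose that $s=N-g-\bar N$ exceeds $g$. Let $\mathfrak{p}$ be the ideal of polynomials over $k$ which vanish at the residue of $J_mz$. It is finitely generated, so there is $c>0$ with $w(f(J_mz))\ge c$ for all $f\in\mathfrak{p}$. The constants $C_1,C_2,C_3$ below do not depend on $i$.

Let $z'=z^{(i)}$ be as in \eqref{divide}; its coordinates lie in $\cO$. Since $k(J_mz')$ contains $k(J_mz)$, we can choose a tuple $\zeta$ of $N-g$ elements among the $\dd_jz_l'$ with $1\le j\le m$ which are algebraically independent over $k$.

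Give each $z_l'$ degree $q^{-di}$ and each entry of $J_mz$ degree $1$. By \eqref{chain} and induction on $j\ge1$, the element $\dd_jz_l'$ is a polynomial over $K$ of degree at most $j$ in $z_l'$ and $J_jz_l$. Relation \eqref{divide} lets us reduce the exponent of $z_l'$ below $q^{di}$ without raising the degree. Hence, for a polynomial $P$ over $k$ of degree at most $D$,
$$P(\zeta)=\sum_\alpha(z')^\alpha P_\alpha(J_mz).$$
Here $\alpha$ takes $q^{dgi}$ values, $\deg P_\alpha\le mD$, and the $P_\alpha$ depend $k$-linearly on $P$.

Requiring that all $P_\alpha$ lie in $\mathfrak{p}$ imposes at most $C_1q^{dgi}D^{\bar N}$ linear conditions. The number of coefficients of $P$ is at least $D^{N-g}/(N-g)!$. So there is a nonzero solution $P$ with $D\le C_2q^{dgi/s}$. Then $P(\zeta)\ne0$, and by \eqref{hder},
$$c\le w(P(\zeta))\le\fh(P(\zeta))\le C_3Dq^{-di}\le C_2C_3\,q^{-di(1-g/s)}.$$
This is false for large $i$.
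\end{proof}

We can now prove the central result of the paper.

\begin{proposition}\label{key}
If $x\in\Delta_H^g$ is independent modulo $k$, then $x$ is free over $k$.
\end{proposition}

\begin{proof}
Let $L\in\cL_0$. Applying \eqref{flat} to $T^iL\in\cL_0$ shows that $T^iL$ has order and degree at most $\wt(L)$, for every $i$. Now $L(x_l)$ differs from $(T^iL)(x_l^{(i)})$ by an element of $\Kbar$. So $\fh(L(x_l))=O(q^{-di})$ for all $i$, that is, $\fh(L(x_l))=0$. The element $L(x_l)$ lies in $\ult{K'}$ for a finite extension $K'/K$, and its characteristic polynomial over $\ult{K}$ then has coefficients in $k$. This proves (a).

We prove (b) by induction on $g$, the case $g=0$ being trivial. We have $\fh(x_1)>0$, and the poles of $\Delta$ lie in a finite set. So we can choose $v$ with $x_1\notin\cO$. Split $x$ along $\cO$ as $\psi(x)=(y,z)$, where $y$ and $z$ have lengths $g'$ and $g''$. Then $g'\ge1$, since otherwise $\Phi_a(x)=\psi'\psi(x)$ would be integral, and so would $x$.

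The tuple $z$ is independent modulo $k$. By induction and Lemma~\ref{liouville}, at least $g''\delta_m-C$ entries of $J_mz$ have algebraically independent residues over $k$, with $C$ independent of $m$. They generate over $k$ a field $k_0$ on which $w$ is trivial. By Proposition~\ref{local},
\begin{align*}
\trdeg_kk(J_mx)&\ge\trdeg_kk_0+\trdeg_{k_0}k_0(J_my)\\
&\ge g\delta_m-C-g-g^2.\qedhere
\end{align*}
\end{proof}

\subsection{Division points}

\begin{proposition}\label{division}
Let $\xi\in(\ult{\Dd})^g$ be represented by a sequence of bounded height. If $\xi$ is independent modulo $\Kbar$, then it is free over $\ult{K}$.
\end{proposition}

\begin{proof}
Any two conjugates over $K$ of a point of $\Dd$ differ by a torsion point. Let $L\in\cL_0$ be defined over a finite extension $K'$. By Lemma~\ref{kernel}(ii), $L(\xi_l(n))$ is fixed by $\Aut(\Kbar/K')$. Being separable over $K'$, it lies in $K'$. This proves (a).

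Let $v$ lie above the infinite place of $\Fq(t)$. The periods of the exponential of $\Phi$ at $v$, together with logarithms of generators of $\Delta$, generate a finite separable extension of $K_v$. This extension contains $\Dd$. Condition (b) is unchanged by a finite separable extension of $K$, so we may assume that $\Dd\subset K_v$.

By the analytic uniformization, the closure $\Theta$ of $\Ptor$ in $K_v$ is a compact group isomorphic to $(\Fq((1/t))/A)^d$. The canonical measure in Theorem~\ref{faber} is a limit of measures on $\Theta^g$, so it is supported there. It is proportional to its pullback by each $\Phi_{t^i}$, so it is invariant under translation by the $t$-power torsion, which is dense. Hence it is the Haar measure of $\Theta^g$.

Let $\mu_n$ be the uniform measure on the points $\sigma\xi(n)-\xi(n)$, for $\sigma\in\Aut(\Kbar/K)$. We claim that $\mu_n$ tends to the Haar measure. Let $\mu_n'$ be the distribution of the difference of two independent conjugates of $\xi(n)$. It is a convex combination of Galois orbits of torsion points.

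For a nonzero $\Phi$-linear form $\varphi$, each fibre of $\varphi$ has $\mu_n'$-mass at most $1/[K(\varphi(\xi(n))):K]$. This tends to $0$ by Northcott's theorem, since $\varphi(\xi)$ has bounded height and is not constant. By Theorem~\ref{scanlon} and Lemma~\ref{forms}, the mass of every proper closed subvariety tends to $0$. On the other hand, $K$ is countable. So Theorem~\ref{faber} shows that, for a given continuous function and $\epsilon>0$, all torsion orbits outside some proper closed subvariety have average within $\epsilon$ of the Haar integral. Thus $\mu_n'$ tends to the Haar measure. The Fourier transform of $\mu_n'$ is $|\widehat{\mu_n}|^2$, and the claim follows.

Suppose now that the $\dd_j\xi_l$ with $j\in I_m$ are algebraically dependent over $\ult{K}$. For almost all $n$ we get a nonzero differential polynomial $P_n$ over $K$, of bounded degree and supported on $I_m$, which vanishes at all conjugates of $\xi(n)$. Scale $P_n(X+\xi(n))$ so that its largest coefficient has $v$-adic absolute value $1$. As $K_v$ is locally compact, these polynomials converge to a nonzero $P$ over $K_v$. Each vanishes on the support of $\mu_n$, and the $\dd_j$ are continuous. So $P$ vanishes on $\Theta^g$.

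However, the image of $\Ptor$ under $(\dd_j)_{j\in I_m}$ is a group on which no nonzero additive polynomial vanishes, by Lemma~\ref{kernel}(ii). It is therefore Zariski dense, and so is its $g$-th power. This forces $P=0$, a contradiction. Hence (b) holds with $C=0$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proposition}\label{tower}
Let $x\in(\ult{\Dd})^g$ be independent modulo $\Kbar$.
\begin{enumerate}
\item[(i)] The $x_l$ are algebraically independent over every Hasse field of finite transcendence degree over $K$.
\item[(ii)] If $e=0$, all the $\dd_jx_l$ are algebraically independent over $\Kbar$.
\item[(iii)] Suppose that $e=0$ and $x\in(\ult{\Delta})^g$. Then the $\dd_jx_l$ are algebraically independent over the field of all $c\in\ult{K}$ such that $h(c(n))/h(\varphi(x(n)))\to0$ for every nonzero $\Phi$-linear form $\varphi$.
\end{enumerate}
\end{proposition}

\begin{proof}
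Every point of $\Dd$ is the sum of a point of $\Delta$ and a point of bounded height. Indeed, let $\gamma_i$ generate $\Delta$ over $A$, and suppose that $\Phi_b(\alpha)=\sum\Phi_{b_i}(\gamma_i)$. Dividing each $b_i$ by $b$ with remainder gives $\gamma\in\Delta$ with $\hhat(\alpha-\gamma)\le\sum\hhat(\gamma_i)$.

Write $x=\gamma+\xi$ in this way, and split $\xi$ along $\Kbar$. Enlarge $K$ separably, and enlarge $\Delta$, so that $\Delta$ contains the resulting constant coordinates. The same isogeny takes $x$ to a pair $(y^0,x')$, where $x'$ has coordinates in $\ult{\Delta}$. By Proposition~\ref{division}, $y^0$ is free over $k_0=\ult{K}$, since translation by a $\ult{K}$-point preserves freeness. In case (iii) we omit this step and put $x'=x$.

If $x'$ is nonempty, it is not constant, so $H_n=\max_lh(x_l'(n))$ tends to infinity. Let $k_1$ be the field $k$ attached to this scale, and split $x'$ along $k_1$ as $(y^1,x'')$. The tuple $y^1$ is nonempty, and it is free over $k_1$ by Proposition~\ref{key}. Repeat this with $x''$. We obtain an isogeny taking $x$ to $(y^0,\dots,y^s)$, and Hasse fields $k_0\supset\dots\supset k_s$, such that $y^i$ is free over $k_i$ and $k_i$ contains the coordinates of $y^{i+1},\dots,y^s$.

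Let $k'$ be a Hasse field as in (i). By Lemma~\ref{free}, the coordinates of $y^i$ are algebraically independent over $k_ik'$, for each $i$. As isogenies preserve transcendence degrees, (i) follows. If $e=0$, the same lemma shows that all the $\dd_jx_l$ are algebraically independent over $k_s$, which gives (ii). In case (iii), each scale equals $h(\varphi(x(n)))$ for some $\varphi\ne0$ and almost all $n$. So $k_s$ contains the field in (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixed}]
The group $\Lambda$ lies in the prime-to-$p$ division hull of a finitely generated group. After a finite extension of $K$, we may thus assume that $G$ is defined over $K$, that $\Lambda\subset G(\Ks)$, and that $\Gamma\subset(\Dd)^g$. Choose a sequence in $X\cap(\Gamma\times\Lambda)$ which eventually leaves every proper closed subvariety of $X$. It defines a generic point $(x,\lambda)$ of $X$ over $\Kbar$.

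Let $k'$ be the Hasse field generated by $\Ks(\lambda)$. We bound its transcendence degree by the usual descent, as in \cite{AV,Hru}. For each $r$, the group $\Lambda/p^r\Lambda$ is finite. So $\lambda=p^r\lambda'+\lambda_0$, with $\lambda'\in\ult{\Lambda}$ and $\lambda_0\in\Lambda$. Multiplication by $p^r$ factors through the $r$-th relative Frobenius, and hence
$$\Ks(\lambda)\subset\Ks\cdot\Ks(\lambda')^{p^r}.$$
The field on the right is stable under $\dd_j$ for $j<p^r$, and has transcendence degree at most $\dim G$ over $K$. Letting $r\to\infty$ gives $\trdeg_Kk'\le\dim G$.

Split $x$ along $\Kbar$ as $\psi(x)=(y,z)$, with $y$ of length $g'$. By Proposition~\ref{tower}(i), the coordinates of $y$ are algebraically independent over $k'$. Let $X_1$ and $Y$ be the closures of the two projections of $X$. Then $\dim X_1=g'$ and $\dim X=g'+\dim Y$, so $X=X_1\times Y$.

Finally, $X_1$ lies in a fibre of the map given by the last $g-g'$ rows of $\psi$. The kernel of this map is an algebraic $\Phi$-submodule of dimension $g'$. So $X_1$ is a translate of its identity component $B$, and we may translate by any $\gamma\in X_1\cap\Gamma$.
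\end{proof}

\begin{proof}[Proof of Theorem~\ref{diff}]
Let $Z\subset\Gamma$ be the set of common zeros. By Theorem~\ref{mixed}, each irreducible component of its Zariski closure is a coset $\gamma+B$. It suffices to show that every polynomial $P$ of the system vanishes on $\gamma+B(\Ks)$.

Choose a generic point $x\in\ult{Z}$ of $\gamma+B$, and write $\psi(x)=(y,z)$ as in the previous proof. Define $\iota:\Ga^{g'}\to\Ga^g$ by $\iota(W)=\psi'(W,0)$. Then $\psi\iota(W)=(\Phi_a(W),0)$. So $\iota$ has image $B$, and it maps $(\Ks)^{g'}$ onto $B(\Ks)$, because $\Phi_a$ is separable.

Write $x=\gamma+\iota(y')$, with $y'\in(\ult{\Ks})^{g'}$. Then $\Phi_a(y')-y$ is constant. By Proposition~\ref{tower}(ii), the derivatives of $y$ are algebraically independent over $\Kbar$, and hence so are those of $y'$. The differential polynomial $P(\gamma+\iota(W))$ vanishes at $y'$, so it is identically zero.
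\end{proof}

\begin{proof}[Proof of Theorem~\ref{moving}]
Enumerate the nonzero $\Phi$-linear forms as $\varphi_1,\varphi_2,\dots$. If the theorem fails, then for each $n$ there are a point $x(n)\in\Gamma$ and a nonzero differential polynomial $P_n$, of order and degree at most $D$, such that
$$P_n(x(n))=0\qquad\text{and}\qquad h(\varphi_i(x(n)))>n\,(h(P_n)+1)\quad\text{for }i\le n.$$
The point $x$ is independent modulo $\Kbar$. The $P_n$ define a nonzero differential polynomial which vanishes at $x$ and has coefficients in the field of Proposition~\ref{tower}(iii). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{units}]
For (i), consider the pairs $(f(\lambda),\lambda)$ which lie in $\Gamma\times\Lambda$. By Theorem~\ref{mixed}, each component of their Zariski closure is a product $X_1\times Y$. Over the domain of $f$, which meets $Y$, this product lies in the graph of $f$. So $X_1$ is a point. For sums of $S$-units, take $G=\Gm^r$ and $f=y_1+\dots+y_r$.

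For (ii), let $\gamma=y_1+\dots+y_r$ be a sum of $S$-units. The local estimates preceding \eqref{hder} show that $\dd_jy_i/y_i$ has height $O(\deg S+1)$ for $j\le r$. By Cramer's rule, the $r$ vectors $(\dd_jy_i/y_i)_{0\le j\le r}$ in $K^{r+1}$ are annihilated by a nonzero vector $(c_j)$ whose entries have height $O(\deg S+1)$. Then $\sum_jc_j\dd_j\gamma=0$. Theorem~\ref{moving} with $g=1$ gives $h(\varphi(\gamma))=O(\deg S+1)$ for one of finitely many nonzero endomorphisms $\varphi$. Since $h(\gamma)\le h(\varphi(\gamma))+O(1)$, the bound follows.
\end{proof}

\end{document}
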